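# Large random matrices with arbitrary linear correlations: Fluctuations and asymptotic independence at the edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectral edges of large random matrices that are sums of independent random matrices of small Hilbert–Schmidt norm. The covariance of the entries is only required to be a well-conditioned operator. No decay of correlations, product structure, or independence of rows or columns is assumed. For real symmetric and complex Hermitian matrices, we prove that the extremal eigenvalues at every regular edge have Tracy–Widom fluctuations, and that distinct edges are asymptotically independent. We also obtain the Tracy–Widom law for the largest eigenvalue of a real sample covariance matrix whose data are an arbitrary well-conditioned linear image of independent bounded variables. The correct centering is in general not that of the Gaussian model: third moments can move the edge by much more than its fluctuations.

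## 1. Introduction

Hachem, Hardy and Najim [HHN] proved that each regular soft edge of a complex Gaussian correlated Wishart matrix carries a Tracy–Widom law, and that different edges decouple. In their model the samples are independent and share one covariance matrix. This paper asks how much of that picture survives when every entry of the matrix may be correlated with every other one, and the randomness is not Gaussian.

*The model.* Let $A$ be a deterministic matrix, $Z_0$ a centered Gaussian matrix (possibly zero), and $(Z_\alpha)_{\alpha\ge1}$ finitely many centered random matrices, all independent. We consider two settings.

- **(H)** The matrices are $N\times N$, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), and $H=A+Z_0+\sum_{\alpha\ge1} Z_\alpha$.
- **(W)** The matrices are real and $N\times n$, with $1+c\le n/N\le C$, and $X=A+Z_0+\sum_{\alpha\ge1} Z_\alpha$. We study the Wishart matrix $XX^*$ through $H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$, and we keep the letters $A,Z_\alpha$ for the symmetrized matrices.

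The main example is
$$\operatorname{vec}X=\operatorname{vec}A+N^{-1/2}\,\mathbf T\xi, \tag{1.1}$$
or the same formula for $H$. Here $\xi$ has independent standardized coordinates and $\mathbf T$ is an arbitrary matrix with $c\le \mathbf T\mathbf T^*\le C$. The correlation structure of [HHN] is $\mathbf T=\Sigma^{1/2}\otimes I$.

*Global regime.* At the macroscopic scale no structure is needed. Brailovskaya and van Handel [BvH] showed that the spectrum of such a sum is close to that of the Gaussian matrix with the same covariance. Bandeira, Boedihardjo and van Handel [BBvH] showed that the latter is described by a matrix Dyson equation. Their error bounds are much larger than the fluctuation scale $N^{-2/3}$.

*Local regime: Structured correlations.* For $\mathbf T=\Sigma^{1/2}\otimes I$, the Tracy–Widom law is known for real and complex entries and at internal edges [EK, HHN, LS, KY, FJ]. Separable covariances are treated in [Y]. Recent local laws and edge universality results allow nonlinear dependence inside each sample, but keep the samples independent [BX, FMPW, CL].

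*Local regime: Decaying correlations.* The closest earlier result is due to Alt, Erdős, Krüger and Schröder [AEKS], building on [EKS]. They prove universality at all regular edges in setting (H), assuming that the joint cumulants of the entries decay polynomially, or satisfy related summability conditions. Such conditions are tied to the coordinate basis and are not available for a general $\mathbf T$. Their conclusion, which centers the eigenvalues at the edge of the Dyson equation, is in fact false in our generality (Section 3.2).

*Main results.* We write $|\cdot|$ for the Hilbert–Schmidt or Euclidean norm and $\|\cdot\|$ for the operator norm.

**Assumption 1.** We have $\|A\|\le C$. For some $\delta>0$, almost surely $|Z_\alpha|\le R=R_N\le N^{-1/3-\delta}$ for all $\alpha\ge1$.

**Assumption 2.** For every deterministic $B$ of the same shape and symmetry as $H$,
$$\frac cN|B|^2\le \operatorname{Var}\operatorname{tr}(BH)\le \frac CN|B|^2 .$$

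Model (1.1) satisfies both assumptions as soon as $\|A\|\le C$ and $|\xi_\alpha|\le N^{1/6-2\delta}$.

**Theorem 1.** *Under Assumptions 1 and 2, the following hold.*

(a) *Extremal eigenvalues: in setting (H), the spectrum ends within $N^{-2/3+\varepsilon}$ of a deterministic point at each regular edge.*

(b) *Tracy–Widom fluctuations: the eigenvalues at such an edge converge to the Airy$_\beta$ points at the scale $N^{-2/3}$.*

(c) *Asymptotic independence: distinct regular edges are asymptotically independent.*

(d) *Wishart matrices: in setting (W), the largest eigenvalue of $XX^*$ has Tracy–Widom fluctuations if the rightmost edge is regular.*

The proof compares $H$ with a matrix that has the same first three moments and a Gaussian component of order one. This strategy goes back to [TV, EYY]. The interpolation and the induction on scales that we use are those of Knowles and Yin [KY].

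The new difficulty is that the $Z_\alpha$ may have any rank and any eigenvectors, so estimates on resolvent entries do not control the expansion. We use weighted Hilbert–Schmidt estimates instead. In each fourth-order term, two copies of $Z_\alpha$ are summed over $\alpha$ by Assumption 2. The other two are absorbed by the power $|G|^{3/4}$ of the resolvent, which is exactly what a square-root edge allows.

*Organization of the paper.* Section 2 defines regular edges and Section 3 gives the precise statements. Section 4 treats the comparison matrix, and Section 5 transfers the results to $H$.

*Notation.* An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $|\xi|\le N^\varepsilon\zeta$ w.o.p. for every $\varepsilon>0$, uniformly in all parameters. Positive constants $c,C$ do not depend on $N$, and $N$ is always large.

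## 2. Limiting spectrum, regularity and extremal eigenvalues

### 2.1. The Dyson equation

Let $\mathcal S[B]=\mathbb E\,(H-A)B(H-A)$. This map preserves positivity. By Assumption 2, $\mathbb E|u^*(H-A)v|^2\le C/N$ for unit vectors $u,v$. Hence
$$\mathcal S[B]\le \frac CN(\operatorname{tr}B)\,I\quad(B\ge0),\qquad \sum_{\alpha\ge1}\sigma_\alpha^2\le CN,\quad\text{where }\sigma_\alpha^2=\mathbb E|Z_\alpha|^2. \tag{2.1}$$
For $\operatorname{Im}z>0$, the Dyson equation
$$-M(z)^{-1}=z-A+\mathcal S[M(z)] \tag{2.2}$$
has a unique solution with $\operatorname{Im}M>0$ [HRS]. It is the Stieltjes transform of a compactly supported, positive, matrix-valued measure. We call the support of this measure the *deterministic spectrum*, and we set $m=N^{-1}\operatorname{tr}M$.

### 2.2. Regular edges

**Definition 2.1.** A point $\mathfrak b=\mathfrak b^{(N)}$ of the deterministic spectrum is a *regular right edge* if there are $c_0,C>0$ and $\gamma=\gamma^{(N)}\in[c_0,C]$ such that:

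1. the interval $(\mathfrak b,\mathfrak b+c_0)$ does not meet the deterministic spectrum, and $\|M\|\le C$ on it;
2. $m(\mathfrak b+x)-m(\mathfrak b+)=\gamma^{3/2}\sqrt x\,(1+o(1))$ as $x\downarrow0$, uniformly in $N$.

Regular left edges are defined by changing $H$ into $-H$.

The second condition expresses a square-root edge. In setting (H) it is automatic at an edge adjacent to a gap, if $M$ is bounded in a complex neighborhood of that edge [AEK, AEKS]. The bound on $M$ plays the role of the regularity condition of [HHN]: it excludes critical spikes but allows outliers.

The *extremal eigenvalues* at $\mathfrak b$ are the eigenvalues $\lambda_1^{\mathfrak b}\ge\lambda_2^{\mathfrak b}\ge\cdots$ of $H$ that lie below $\mathfrak b+c_0/2$.

## 3. Fluctuations around the edges

### 3.1. Tracy–Widom fluctuations and asymptotic independence

Let $a_1>a_2>\cdots$ be the Airy$_\beta$ points, that is, the joint limit in law of $N^{2/3}(\lambda_k-2)$ for the GOE or GUE. Then $a_1$ has the Tracy–Widom law.

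**Theorem 2.** *Consider setting (H) under Assumptions 1 and 2, and let $\mathfrak b$ be a regular right edge. There is a deterministic $\mathfrak b_N=\mathfrak b+O(R+N^{-1})$ with the following properties.*

(a) *For every $\varepsilon>0$, w.o.p. $H$ has no eigenvalue in $[\mathfrak b_N+N^{-2/3+\varepsilon},\mathfrak b+c_0/2]$.*

(b) *For every fixed $k$, the vector $\big(\gamma N^{2/3}(\lambda_l^{\mathfrak b}-\mathfrak b_N)\big)_{l\le k}$ converges in law to $(a_l)_{l\le k}$.*

(c) *The analogous statements hold at regular left edges. For finitely many regular edges at mutual distance at least $c$, the vectors in (b) converge jointly to independent limits.*

*If $\mathbb E Z_\alpha^{\otimes3}=0$ for all $\alpha$, one may take $\mathfrak b_N=\mathfrak b$.*

**Theorem 3.** *Consider setting (W) under Assumptions 1 and 2. Suppose that the largest point $\mathfrak b$ of the deterministic spectrum is a regular edge. There is a deterministic $\mathfrak b_N=\mathfrak b+O(R+N^{-1})$ such that*
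$$\frac{\gamma}{2\mathfrak b}\,N^{2/3}\big(\lambda_{\max}(XX^*)-\mathfrak b_N^2\big)$$
*converges in law to the Tracy–Widom distribution with $\beta=1$. If all third moments vanish, one may take $\mathfrak b_N=\mathfrak b$.*

### 3.2. Third moments move the edge

Let $x_1,\dots,x_{N^2}\in\mathbb R^N$ have i.i.d. coordinates, uniform on $[-\sqrt3,\sqrt3]$. Put $A=Z_0=0$ and $Z_\alpha=N^{-3/2}(x_\alpha x_\alpha^*-I)$. Both assumptions hold, with $R=CN^{-1/2}$, and $\mathfrak b=2+O(N^{-1})$.

On the other hand, $H$ is an affine function of a white sample covariance matrix. Rigidity for that matrix [BEKYY] gives $|\lambda_{\max}(H)-2-N^{-1/2}|\prec N^{-2/3}$. So $\mathfrak b_N-\mathfrak b$ can be of order $R$, which is much larger than the fluctuations.

### 3.3. Scope

Theorem 3 applies to principal component analysis of data with arbitrary linear dependence across both variables and samples. Theorem 2 applies, for instance, to Hamiltonians with independent bounded coefficients of comparable variances in any orthonormal basis of matrices.

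The lower bound in Assumption 2 cannot simply be dropped, as block-diagonal matrices show. The exponent $1/3$ in Assumption 1 is probably not optimal, but it cannot be taken below $1/6$, where sparse matrices develop Gaussian edge fluctuations [HLY]. In setting (W) we treat only the largest eigenvalue, which is the case covered by the Gaussian result quoted below. The bulk and the hard edge are not considered.

## 4. A comparison matrix with a Gaussian component

### 4.1. Construction and results used

For $\alpha\ge1$, let $b_\alpha$ be Bernoulli with parameter $1/8$, and let $g_\alpha$ be a centered Gaussian matrix with half the covariance of $Z_\alpha$. All these variables are independent of each other and of the $Z_\alpha$. Then
$$Z'_\alpha=2b_\alpha Z_\alpha+g_\alpha$$
has the same moments of order one, two and three as $Z_\alpha$. If all third moments vanish, we instead take $Z'_\alpha$ Gaussian with the covariance of $Z_\alpha$. Set $H'=A+Z_0+\sum_{\alpha\ge1} Z'_\alpha$.

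Let $W_s$ be matrix Brownian motion. In setting (H), $W_1$ is the GOE or GUE with limiting spectrum $[-2,2]$. In setting (W), it is the symmetrization of a matrix with i.i.d. $\mathcal N(0,1/N)$ entries. We have
$$\mathbb E\,W_1BW_1=\mathcal S_0[B]+\mathcal S_1[B],\qquad \|\mathcal S_1[B]\|\le \|B\|/N,$$
where $\mathcal S_0[B]=N^{-1}(\operatorname{tr}B)I$ in (H), and $\mathcal S_0[B]=N^{-1}\operatorname{diag}\big((\operatorname{tr}B_{22})I_N,(\operatorname{tr}B_{11})I_n\big)$ in (W).

The Gaussian part of $H'$ has at least half the covariance of $H$. By Assumption 2 there is therefore a constant $t>0$ such that, in law,
$$H'=Y+W_t,\qquad Y\text{ independent of }W. \tag{4.1}$$
Here $Y$ is the sum of $A$, a Gaussian matrix, and the $2b_\alpha Z_\alpha$. (The last terms are absent when the $Z'_\alpha$ are Gaussian.) The analogue of $\mathcal S$ for $Y$ is the positive map $\mathcal S_Y=\mathcal S-t\mathcal S_0-t\mathcal S_1$.

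We use two known results. The first combines the spectrum and resolvent estimates of [BvH] and [BBvH].

**Theorem A.** *Let $Y$ be as above, possibly shifted by a bounded deterministic matrix. Let $\mathbf V$ be the matrix-valued measure given by its Dyson equation.*

(i) *For every $\varepsilon>0$, w.o.p. the spectrum of $Y$ lies within $\varepsilon$ of $\operatorname{supp}\mathbf V$.*

(ii) *For $h\in C_c^\infty(\mathbb R)$, we have $\|\mathbb Eh(Y)-\int h\,d\mathbf V\|\le C_h\varepsilon_N$. Here $\varepsilon_N=R+N^{-1}$ in general, and $\varepsilon_N=N^{-1}$ if $Y$ is Gaussian.*

The second result concerns $Y+W_t$ for fixed $Y$, which is governed by the equation
$$\Omega=z+t\,\mathcal S_0[(Y-\Omega)^{-1}]. \tag{4.2}$$
In (H) the unknown is a scalar $\Omega=w$, and (4.2) reads $z=\varphi_Y(w)$, where
$$\varphi_Y(w)=w-tf(w),\qquad f(w)=N^{-1}\operatorname{tr}(Y-w)^{-1}.$$
In (W), let $Y_0$ be the $N\times n$ block of $Y$, and write $\Omega=\operatorname{diag}(\omega_1I_N,\omega_2I_n)$ and $w=\omega_1\omega_2$. Set
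$$f(w)=N^{-1}\operatorname{tr}(Y_0Y_0^*-w)^{-1},\qquad \tilde f(w)=N^{-1}\operatorname{tr}(Y_0^*Y_0-w)^{-1}=f(w)-\frac{n-N}{Nw}.$$
Then (4.2) reads $z=\omega_2(1-tf)=\omega_1(1-t\tilde f)$. Thus $z=\varphi_Y(w)$, with $\varphi_Y^2=w(1-tf)(1-t\tilde f)$.

We call a real $w_Y$ a *good critical point* if $\|Y\|\le C$, $\varphi_Y'(w_Y)=0$, $\varphi_Y''(w_Y)\ge c$, and
$$\operatorname{dist}(w_Y,\operatorname{spec}Y)\ge c\ \text{ in (H)},\qquad w_Y\ge\|Y\|^2+c\ \text{ in (W)}.$$
Put $\mathfrak b(Y)=\varphi_Y(w_Y)$. For $z$ near $\mathfrak b(Y)$ with $\operatorname{Im}z\ge0$, equation (4.2) has the solution
$$w(z)=w_Y+\Big(\frac{2(z-\mathfrak b(Y))}{\varphi_Y''(w_Y)}\Big)^{1/2}+O(|z-\mathfrak b(Y)|),$$
and $M_Y(z)=(Y-\Omega(z))^{-1}$ is bounded. We define $\gamma(Y)$ by
$$N^{-1}\operatorname{tr}M_Y(z)=\text{const}+\gamma(Y)^{3/2}(z-\mathfrak b(Y))^{1/2}+O(|z-\mathfrak b(Y)|). \tag{4.3}$$

**Theorem B.** *Let $Y$ be deterministic with a good critical point, and let $c\le t\le C$. There is $c'>0$ such that:*

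(i) *for every $\varepsilon>0$, w.o.p. $Y+W_t$ has no eigenvalue in $[\mathfrak b(Y)+N^{-2/3+\varepsilon},\mathfrak b(Y)+c']$;*

(ii) *in (H), the $k$ largest eigenvalues below $\mathfrak b(Y)+c'$ w.o.p. have deterministic labels. Centered by $\mathfrak b(Y)$ and multiplied by $\gamma(Y)N^{2/3}$, they converge in law to $(a_1,\dots,a_k)$. In (W), the same convergence holds for the largest eigenvalue.*

In (H) this is a special case of the edge universality and band rigidity theorems of [AEKS]. Their equation also contains $\mathcal S_1$, which moves the edge by $O(N^{-1})$. See [CP] for the complex case. In (W) it is the Gaussian case of the rigidity and Tracy–Widom theorems for signal-plus-noise matrices [ZLP]; see also [DY].

### 4.2. The edge of the comparison matrix

**Proposition 4.1.** *There is a deterministic $\mathfrak b_N=\mathfrak b+O(\varepsilon_N)$ such that, w.o.p., $Y$ has a good critical point with $\gamma(Y)=\gamma+o(1)$. Moreover $|\mathfrak b(Y)-\mathfrak b_N|\prec N^{-5/6}$.*

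*Proof.* For $x\in(\mathfrak b,\mathfrak b+c)$, put $M=M(x)$ and $\Omega(x)=x+t\mathcal S_0[M]$. The matrix $M$ is Hermitian and bounded, and $M^{-1}$ is bounded by (2.2).

*Step 1: Stability.* Differentiating (2.2) gives $M'=M(I+\mathcal S[M'])M\ge0$, so $m'\ge c$. The matrix $P=M'/m'$ therefore satisfies
$$\operatorname{tr}P=N,\qquad P=M\big(1/m'+\mathcal S[P]\big)M\le C.$$

We claim that $\mathcal S_0[P]\ge c$. This is clear in (H). In (W), one diagonal block of $P$ has trace at least $N/2$. If $\Pi$ projects on the other block, then $P\ge cM\Pi M-O(N^{-1})$. Since $-M\ge c$ above the rightmost edge, we get $\operatorname{tr}\Pi P\ge cN$, which proves the claim.

It follows that $P\ge c$ and $M\mathcal S_Y[P]M\le(1-c)P$. Hence the positive map $B\mapsto M\mathcal S_Y[B]M$ has norm at most $1-c$ for the norm $\|P^{-1/2}BP^{-1/2}\|$, which is equivalent to $\|B\|$.

*Step 2: A gap in the spectrum of $Y$.* The Dyson equation of $Y-\Omega(x)$ is
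$$-\widetilde M^{-1}=\zeta+\Omega(x)-A+\mathcal S_Y[\widetilde M].$$
At $\zeta=0$, the matrix $M$ solves it up to $O(N^{-1})$. By Step 1 and the implicit function theorem, it has an analytic solution in a disc $|\zeta|\le c_1$, with $\widetilde M(0)=M+O(N^{-1})$. The radius does not depend on $x$ or $N$.

For real $\zeta$ this solution is Hermitian. Its derivative is positive definite, by the Neumann series and after decreasing $c_1$. So its imaginary part is positive just above the real axis, and it is the solution of [HRS]. The deterministic spectrum of $Y-\Omega(x)$ thus avoids $(-c_1,c_1)$.

In (W), that spectrum is also negative. Indeed, by Lehner's formula [L], its maximum equals
$$\inf_{B>0}\lambda_{\max}\big(B^{-1}+A-\Omega(x)+\mathcal S_Y[B]\big),$$
and $B=-\widetilde M(0)$ gives the value $0$.

Let $w_x$ be the value of $w$ associated with $\Omega(x)$, and let $w_*=\lim_{x\downarrow\mathfrak b}w_x$. By Theorem A(i), there is an event $\mathcal E$ of overwhelming probability on which $\|Y\|\le C$ and
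$$\operatorname{dist}(w_*,\operatorname{spec}Y)\ge c\ \text{ in (H)},\qquad w_*\ge\|Y\|^2+c\ \text{ in (W)}.$$
In (W), the numbers $\omega_1,\omega_2$ are also bounded below, because $Y-\Omega(x)\le -c$.

*Step 3: The critical point.* Define $\bar\varphi$ like $\varphi_Y$, with $f$ replaced by $\mathbb E[f;\mathcal E]$. It is analytic and bounded on a fixed disc around $w_*$. Theorem A(ii), with $h(\lambda)=1/\lambda$ near the spectrum, gives
$$\mathbb E[(Y-\Omega(x))^{-1};\mathcal E]=M(x)+O(\varepsilon_N).$$
Taking traces of the diagonal blocks, we obtain $\bar\varphi(w_x)=x+O(\varepsilon_N)$.

The entries of $\Omega(x)$ increase with $x$, so Definition 2.1 gives $w_x-w_*\asymp\sqrt{x-\mathfrak b}$. Therefore, for $w\in[w_*,w_*+c]$,
$$c(w-w_*)^2-C\varepsilon_N\le\bar\varphi(w)-\mathfrak b\le C(w-w_*)^2+C\varepsilon_N .$$
This forces $\bar\varphi'(w_*)=O(\varepsilon_N^{1/2})$ and $\bar\varphi''(w_*)\ge c$. Thus $\bar\varphi$ has a nondegenerate local minimum at $w_*+o(1)$. We call its value $\mathfrak b_N$; it equals $\mathfrak b+O(\varepsilon_N)$.

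*Step 4: Concentration.* Let $h$ be smooth and compactly supported, and put $\Phi=N^{-1}\operatorname{tr}h(Y)$. Then $|\nabla\Phi|^2\le C/N$, and the Hessian of $\Phi$ is bounded by $C/N$.

Condition on the Gaussian part of $Y$, and let $\Phi_\alpha$ be obtained by resampling $2b_\alpha Z_\alpha$. Taylor's formula gives
$$\sum_\alpha\mathbb E\big[(\Phi-\Phi_\alpha)^2\,\big|\,(b_\alpha,Z_\alpha)_\alpha\big]\le \frac CN\Big(\Big\|\sum_\alpha Z_\alpha\otimes Z_\alpha\Big\|+\frac1N\Big)+\frac{CR^2}{N^2}\sum_\alpha(|Z_\alpha|^2+\sigma_\alpha^2).$$
Here $Z\otimes Z$ is the rank-one operator $B\mapsto Z\operatorname{tr}(ZB)$ on Hermitian matrices. By the matrix Chernoff inequality [Tr], the norm on the right is $\prec N^{-1}+R^2$. By Bernstein's inequality, the last sum is $\prec N$. The right side is thus $\prec N^{-5/3}$.

The moment form of the Efron–Stein inequality [BBLM] now bounds the conditional fluctuations of $\Phi$ by $N^{-5/6}$, in the sense of $\prec$. The conditional mean has fluctuations $\prec N^{-1}$, by Gaussian concentration.

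On $\mathcal E$, the real and imaginary parts of $f(w)$ are statistics of this type, up to a deterministic term in (W). A union bound gives $|\varphi_Y-\bar\varphi|\prec N^{-5/6}$ uniformly on a smaller disc. This yields the good critical point and the bound on $\mathfrak b(Y)$.

Finally, $\varphi_Y(w_x)=x+o(1)$ implies $N^{-1}\operatorname{tr}M_Y(x)=m(x)+o(1)$ when $x-\mathfrak b$ is a fixed small positive number. Comparing (4.3) with Definition 2.1 gives $\gamma(Y)=\gamma+o(1)$. ∎

### 4.3. Delocalization at the edge

We use the method of characteristics, as in [vSW, AH]. Fix $Y$ with a good critical point. Let $z=\mathfrak b(Y)+i\eta$ with $N^{-2/3+3\varepsilon}\le\eta\le c$, and set
$$\Omega_s=z+(t-s)\mathcal S_0[M_Y(z)],\qquad G_s=(Y+W_s-\Omega_s)^{-1},\qquad 0\le s\le t .$$
Thus $G_0=M_Y(z)$ and $G_t=(H'-z)^{-1}$.

**Lemma 4.2.** *Let $s_0\in[0,t]$, and let $v$ be a unit vector that is measurable at time $s_0$, in a filtration for which $W$ is a Brownian motion. Then w.o.p.*
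$$\operatorname{Im}v^*G_tv\le2\operatorname{Im}v^*G_{s_0}v .$$

*Proof.* Put $K=\operatorname{Im}\mathcal S_0[M_Y(z)]$. This matrix is scalar on each block, and $K\asymp\sqrt\eta$ by the formula for $w(z)$. With $\tau_s=t-s+c\sqrt\eta$, we have $\operatorname{Im}\Omega_s\ge\tau_sK$. The identities $\operatorname{Im}G=G(\operatorname{Im}\Omega)G^*=G^*(\operatorname{Im}\Omega)G$ then give
$$G_sKG_s^*\le\tau_s^{-1}\operatorname{Im}G_s,\qquad G_s^*KG_s\le\tau_s^{-1}\operatorname{Im}G_s,\qquad\|G_s\|\le \frac{C}{\tau_s\sqrt\eta}. \tag{4.4}$$
By Itô's formula,
$$dG_s=-G_s\,dW_s\,G_s+G_s\big(\mathcal S_0[G_s-G_0]+\mathcal S_1[G_s]\big)G_s\,ds. \tag{4.5}$$

Let $u_s=\|K^{-1}\mathcal S_0[G_s-G_0]\|$. Stop the process when $u_s$ reaches $N^{2\varepsilon}/(N\eta\tau_s)$, a threshold that is $o(1)$. Until then, $|G_s|^2\le CN/\tau_s$ and $\int u_s\tau_s^{-1}ds=o(1)$.

Apply $K^{-1}\mathcal S_0$ to (4.5). The three terms are bounded as follows.

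- The martingale has quadratic variation rate at most $CN^{-3}\eta^{-1}\|G_s\|^2|G_s|^2\le C/(N^2\eta^2\tau_s^3)$.
- The term with $\mathcal S_1$ is at most $CN^{-2}\eta^{-1/2}\|G_s\|\,|G_s|^2\le C/(N\eta\tau_s^2)$.
- The term with $\mathcal S_0$ is at most $u_s(1+u_s)/\tau_s$, by Cauchy–Schwarz and (4.4).

Apply the exponential martingale inequality on dyadic ranges of $\tau_s$. We find that w.o.p., up to the stopping time,
$$u_s\le\int_0^s\frac{u_r(1+u_r)}{\tau_r}\,dr+\frac{N^\varepsilon}{N\eta\tau_s}.$$
The Grönwall factor between times $r$ and $s$ is at most $C\tau_r/\tau_s$. Hence $u_s\le CN^\varepsilon\log N/(N\eta\tau_s)$, and w.o.p. the process is never stopped.

Now let $x_s=\operatorname{Im}v^*G_sv$. By (4.4) and (4.5), its drift is at most $x_s\big(u_s/\tau_s+C/(N\eta\tau_s^2)\big)$. Its quadratic variation rate is at most $Cx_s^2/(N\eta\tau_s^2)$. Since
$$\int_0^t \frac{ds}{N\eta\tau_s^2}\le \frac{C}{N\eta^{3/2}}\le N^{-4\varepsilon},$$
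Itô's formula for $\log x_s$ proves the lemma. ∎

**Corollary 4.3.** *Let $0\le\kappa\le c$ and $N^{-2/3}\le\eta\le1$. For every deterministic unit vector $v$,*
$$|(H'-\mathfrak b_N-\kappa-i\eta)^{-1}v|^2\prec(\kappa+\eta)^{-1/2}. \tag{4.6}$$

*Proof.* We have $\operatorname{Im}G_0=G_0^*(\operatorname{Im}\Omega_0)G_0\le C\sqrt\eta$. Lemma 4.2 with $s_0=0$ and Proposition 4.1 give (4.6) for $\kappa=0$ and $\eta\ge N^{-2/3+3\varepsilon}$. Since $\varepsilon$ is arbitrary, the bound extends to $\eta\ge N^{-2/3}$.

For $\kappa>0$, Theorem B(i) shows that w.o.p. every eigenvalue $\lambda$ of $H'$ satisfies
$$|\lambda-\mathfrak b_N-\kappa-i\eta|\ge cN^{-\varepsilon}|\lambda-\mathfrak b_N-i(\kappa+\eta)|.$$
This reduces the claim to the case $\kappa=0$. ∎

### 4.4. Asymptotic independence

**Proposition 4.4.** *The convergence statements of Theorems 2 and 3 hold for $H'$.*

*Proof.* For a single edge, condition on $Y$ and combine Theorem B with Proposition 4.1. In (W), Theorem A(i) applied to $H'$ excludes eigenvalues far above the edge.

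For several edges in (H), fix $Y$. Let $F_j$ be a smooth compactly supported function of the $k$ rescaled eigenvalues at the $j$-th edge, taken with the deterministic labels of Theorem B. By induction, it suffices to show that $F_1$ and $\widetilde F=F_2\cdots F_p$ have covariance $o(1)$.

We use the Gaussian covariance identity, in the spirit of [Ch]. Let $H^r=Y+W_r+\widetilde W_{t-r}$, where $\widetilde W$ is an independent copy of $W$. Then
$$\operatorname{Cov}(F_1,\widetilde F)=\frac2{\beta N}\int_0^t\mathbb E\operatorname{tr}\big(\nabla F_1(H')\,\nabla\widetilde F(H^r)\big)\,dr .$$
Each gradient is a sum of boundedly many eigenprojections, with coefficients $O(N^{2/3})$. The covariance is therefore bounded by finitely many terms of the form
$$CN^{1/3}\int_0^t\mathbb E\big[|u^*v|^2\mathbf 1_{\mathcal A}\big]\,dr .$$
Here $u$ is an eigenvector of $H'$ and $v$ is an eigenvector of $H^r$, both with fixed labels. On the event $\mathcal A$, the eigenvalue of $u$ is within $CN^{-2/3}$ of the first edge, and that of $v$ is equally close to another edge. Put $s=N^{-1/5}$.

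*Case $r\ge t-s$.* The two eigenvalues are at distance at least $c$, so $|u^*v|\le C\|H'-H^r\|$. Hence $\mathbb E[|u^*v|^2\mathbf 1_{\mathcal A}]\le Cs$. This range contributes $O(N^{1/3}s^2)=O(N^{-1/15})$.

*Case $r\le t-s$.* Add $\widetilde W$ to the initial $\sigma$-field, so that $v$ is measurable at time $t-s$. We may assume that the first edge is a right edge. Take $\eta=N^{-2/3+3\varepsilon}$. Then
$$\Omega_{t-s}=\mathfrak b(Y)+sf(w_Y)+O(s\sqrt\eta).$$
The edge of $Y+W_{t-s}$ is the local minimum of $\varphi_Y+sf$. Since $f'(w_Y)=1/t$, it is at most $\mathfrak b(Y)+sf(w_Y)-cs^2$. Theorem B(i) now gives $\|G_{t-s}\|\le Cs^{-2}$ w.o.p., and so $\operatorname{Im}G_{t-s}\le C\sqrt\eta\,s^{-3}$. By Lemma 4.2, w.o.p. on $\mathcal A$,
$$|u^*v|^2\le C\eta\operatorname{Im}v^*G_tv\le C\eta^{3/2}s^{-3}.$$
This range contributes $O(N^{-1/15+5\varepsilon})$. ∎

## 5. Proof of Theorems 2 and 3

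### 5.1. A deterministic expansion

Fix $z=E+i\eta$, and a vector or matrix $T$ with $|T|=1$. For a Hermitian matrix $H$, set
$$G=(H-z)^{-1},\quad\Gamma=(G^*G)^{1/2},\quad y=GT,\quad\tilde y=\eta G^*y,\quad Q(H)=|y|^2 .$$
Note that $\|\Gamma\|\le1/\eta$ and $|\tilde y|\le|y|$. For a Hermitian perturbation $Z$, define
$$q(H,Z)=\eta^{-1/4}|\Gamma^{3/4}Z|,\qquad d(H,Z)^2=\frac{|\Gamma^{3/4}Zy|^2+|\Gamma^{3/4}Z\tilde y|^2}{\eta^{1/2}\,|y|^2}.$$
The quantity $q$ will be small for each summand. The quantity $d^2$ will be summable over the summands.

**Lemma 5.1.** *Suppose that $q=q(H,Z)\le1/4$, and write $d=d(H,Z)$.*

(a) *We have $Q(H+Z)/Q(H)=1+e_1+e_2+e_3+e_4$. For $j\le3$, $e_j$ is a homogeneous polynomial of degree $j$ in $Z$, and*
$$|e_j|\le C\min(q^j,dq^{j-1})\quad(j\le3),\qquad|e_4|\le C\min(q^4,d^2q^2).$$

(b) *We have $Q(H+Z)\asymp Q(H)$. For every Hermitian $\widehat Z$,*
$$d(H,\widehat Z)\le C\,d(H+Z,\widehat Z)+C\,q(H,\widehat Z)\,d(H,Z).$$

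*Proof.* For $a,b\ge0$ and Hermitian $Z$,
$$|\Gamma^aZ\Gamma^b|\le|\Gamma^{a+b}Z|. \tag{5.1}$$
To see this, diagonalize $\Gamma$, apply Young's inequality to $\Gamma_i^{2a}\Gamma_j^{2b}$, and use $|Z_{ij}|=|Z_{ji}|$. In particular,
$$\|\Gamma^aZ\Gamma^{1-a}\|\le q\quad(0\le a\le1),\qquad\|\Gamma^{1/4}Z\Gamma^{1/2}\|\le\eta^{1/4}q. \tag{5.2}$$

(a) Write $G_Z=(H+Z-z)^{-1}$. Then $G_ZT=\sum_{j\ge0}y_j$, with $y_j=(-GZ)^jy$. For $j\ge1$,
$$|y_j|\le\min(q^j,dq^{j-1})\,|y|.$$
Expand $|\sum_j y_j|^2$, and let $e_4$ collect all terms of degree at least four. The last bound handles every term except $\langle y,y_j\rangle$ with $j\ge4$. For these terms,
$$|\langle y,y_j\rangle|=\eta^{-1}\big|\langle Z\tilde y,\;G(ZG)^{j-2}Zy\rangle\big| .$$
There are $j-1$ resolvents in the last expression, each equal to $\Gamma$ times a commuting unitary. Split the two outer ones into powers $3/4$ and $1/4$, and the inner ones into two halves. By (5.2),
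$$|\langle y,y_j\rangle|\le\eta^{-1}\,|\Gamma^{3/4}Z\tilde y|\cdot\eta^{1/2}q^{j-2}\cdot|\Gamma^{3/4}Zy|\le d^2q^{j-2}|y|^2 .$$

(b) Since $G_Z=(I+GZ)^{-1}G$, the matrices $\Gamma_Z^2=G_Z^*G_Z$ and $\Gamma^2$ are comparable. This gives $Q(H+Z)\asymp Q(H)$. By operator monotonicity, it also gives $\Gamma^{3/2}\le C\Gamma_Z^{3/2}$.

The resolvent series and (5.2) show that $G_Z=\Gamma^{1/4}B\Gamma^{3/4}$ and $G_Z^*=\Gamma^{1/4}B'\Gamma^{3/4}$, with $\|B\|,\|B'\|\le2$. Let $y_Z,\tilde y_Z$ be the analogues of $y,\tilde y$ for $H+Z$. Then
$$y_Z-y=-G_ZZy=-\Gamma^{1/4}B\,\Gamma^{3/4}Zy,$$
$$\tilde y_Z-\tilde y=-G_Z^*Z\tilde y+\eta G_Z^*(y_Z-y)=-\Gamma^{1/4}B'\big(\Gamma^{3/4}Z\tilde y+\eta\Gamma B\,\Gamma^{3/4}Zy\big).$$
Each difference is $\Gamma^{1/4}$ times a factor of norm at most $C\eta^{1/4}d\,|y|$. Multiply by $\Gamma^{3/4}\widehat Z$, use $\|\Gamma^{3/4}\widehat Z\Gamma^{1/4}\|\le q(H,\widehat Z)$, and apply the triangle inequality. ∎

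### 5.2. Summing over the summands

For $\theta\in[0,1]$, let $Z_\alpha^\theta$ be a copy of $Z_\alpha$ with probability $\theta$, and a copy of $Z'_\alpha$ otherwise, independently over $\alpha$. Put
$$H_\theta=A+Z_0+\sum_{\alpha\ge1} Z^\theta_\alpha,\qquad H_\theta^\alpha=H_\theta-Z_\alpha^\theta .$$
Then $H_0$ has the law of $H'$, and $H_1$ has the law of $H$. For bounded $F$,
$$\frac d{d\theta}\mathbb EF(H_\theta)=\sum_{\alpha\ge1}\mathbb E\big[F(H_\theta^\alpha+Z_\alpha)-F(H^\alpha_\theta+Z'_\alpha)\big], \tag{5.3}$$
where $Z_\alpha,Z'_\alpha$ are now independent of $H_\theta$. Terms of degree at most three in the Taylor expansion around $H_\theta^\alpha$ cancel in (5.3).

In this subsection $N^{-1}\le\eta\le1$. We assume that there is a deterministic $\Lambda\ge1$, with $\Lambda^2R^2/\eta\le N^{-\delta/2}$, such that
$$v^*\Gamma^{3/2}v\prec\Lambda\quad\text{for }H_\theta\text{ and }H_\theta^\alpha, \tag{5.4}$$
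uniformly in $\theta$, $\alpha$ and deterministic unit vectors $v$.

Let $Z$ stand for $Z_\alpha$ or $Z'_\alpha$. Fix a small $\varepsilon>0$ and put $q_0=N^\varepsilon\Lambda^{1/2}R\eta^{-1/4}$, which is $o(1)$. Let $\mathcal B$ be the event that $q(H_\theta^\alpha,Z)$ or $q(H_\theta^\alpha,Z_\alpha^\theta)$ exceeds $q_0$.

Both $Z$ and $Z_\alpha^\theta$ are independent of $H_\theta^\alpha$. Applying (5.4) to their eigenvectors gives $q^2\prec\Lambda\eta^{-1/2}|Z|^2$, conditionally on $Z$, and likewise for $Z_\alpha^\theta$. The non-Gaussian part of $Z$ is bounded by $2R$, and its Gaussian part has mean square norm at most $\sigma_\alpha^2\le R^2$. Hence, for every $D$,
$$\mathbb P(\mathcal B)\le N^{-D},\qquad\mathbb E\big[(|Z|^2+|Z|^4)\mathbf 1_{\mathcal B}\big]\le N^{-D}\sigma_\alpha^2. \tag{5.5}$$

**Lemma 5.2.** *Under (5.4), for every fixed integer $p\ge0$ and every $D$,*
$$\sum_{\alpha\ge1}\mathbb E\big[Q(H_\theta^\alpha)^p\,d(H_\theta^\alpha,Z)^2\big]\le N^\varepsilon\Lambda\eta^{-1/2}\,\mathbb EQ(H_\theta)^p+N^{-D}.$$

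*Proof.* Call $\ell_\alpha$ the summand on the left. Since $d^2$ is quadratic in $Z$, the number $\ell_\alpha$ depends on $Z$ only through its covariance. So it is unchanged if $Z$ is replaced by $Z_\alpha^\theta$. Outside $\mathcal B$, Lemma 5.1(b) gives
$$Q(H_\theta^\alpha)^pd(H_\theta^\alpha,Z)^2\le CQ(H_\theta)^pd(H_\theta,Z)^2+Cq_0^2\,Q(H_\theta^\alpha)^pd(H_\theta^\alpha,Z_\alpha^\theta)^2 .$$
On $\mathcal B$, the left side is at most $N^C|Z|^2$. Take expectations, use (5.5), and absorb the term $Cq_0^2\ell_\alpha$. This gives
$$\ell_\alpha\le C\,\mathbb E\big[Q(H_\theta)^pd(H_\theta,Z)^2\big]+N^{-D}\sigma_\alpha^2 .$$

The matrix $H_\theta$ no longer depends on $\alpha$, and it is independent of $Z$. By (2.1),
$$\sum_{\alpha\ge1}\mathbb E\big[|\Gamma^{3/4}Zy|^2\,\big|\,H_\theta\big]\le\operatorname{tr}\big(\Gamma^{3/2}\mathcal S[yy^*]\big)\le\frac CN|y|^2\operatorname{tr}\Gamma^{3/2}.$$
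The same bound holds with $\tilde y$ on the left. Finally, $N^{-1}\operatorname{tr}\Gamma^{3/2}\prec\Lambda$ by (5.4), and $\sum\sigma_\alpha^2\le CN$. ∎

**Corollary 5.3.** *Under (5.4), for all fixed $p$ and $D$, we have $\mathbb EQ(H_\theta)^p\le2\,\mathbb EQ(H')^p+N^{-D}$.*

*Proof.* Apply (5.3) to $F=Q^p$. Outside $\mathcal B$, Lemma 5.1(a) bounds the remainder after degree three by $CQ(H_\theta^\alpha)^pd^2q_0^2$. Indeed, each of its terms contains $e_4$, or at least two factors $e_j$ of total degree at least four.

On $\mathcal B$, the remainder is at most $N^C|Z|^4$, whose contribution is negligible by (5.5) and (2.1). Lemma 5.2 therefore gives
$$\Big|\frac d{d\theta}\mathbb EQ(H_\theta)^p\Big|\le CN^{3\varepsilon}\frac{\Lambda^2R^2}{\eta}\,\mathbb EQ(H_\theta)^p+N^{-D}.$$
The coefficient is $o(1)$ for small $\varepsilon$, and Grönwall's inequality concludes. ∎

### 5.3. Delocalization and extremal eigenvalues

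**Proposition 5.4.** *The bound (4.6) holds for $H_\theta$ and $H_\theta^\alpha$, uniformly in $\theta$ and $\alpha$.*

*Proof.* Fix $E=\mathfrak b_N+\kappa$, and write $\Gamma_\eta$ to show the dependence on $\eta$. The bound is trivial at $\eta=1$. Suppose that it holds on $[\eta_1,1]$.

By functional calculus,
$$\Gamma_{\eta_1}^{3/2}\le C+C\sum_{\eta'}\sqrt{\eta'}\,\Gamma_{\eta'}^2,$$
where $\eta'$ runs over the numbers $2^j\eta_1\le1$, $j\ge0$. Hence $v^*\Gamma_{\eta_1}^{3/2}v\prec1$.

Let $\eta\in[\eta_1N^{-\delta/4},\eta_1]$, with $\eta\ge N^{-2/3}$. Then $\Gamma_\eta\le N^{\delta/4}\Gamma_{\eta_1}$. So (5.4) holds with $\Lambda=N^{3\delta/8}$, and $\Lambda^2R^2/\eta\le N^{-\delta}$ by Assumption 1.

Corollary 5.3 with $T=v$, Corollary 4.3 and Markov's inequality give (4.6) for $H_\theta$ at the scale $\eta$. It follows for $H_\theta^\alpha$, because $Q(H_\theta^\alpha)\asymp Q(H_\theta)$ outside $\mathcal B$. A bounded number of such steps reaches $\eta=N^{-2/3}$. ∎

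*Proof of Theorem 2(a).* Take $\eta=N^{-2/3}$ and $N^{-2/3+\varepsilon}\le\kappa\le c$. Summing (4.6) over a basis gives
$$\eta^2\operatorname{tr}\Gamma^2\prec N\eta^2\kappa^{-1/2}\le N^{-\varepsilon/2}.$$
An eigenvalue within $\eta$ of $\mathfrak b_N+\kappa$ would make the left side at least $1/2$. A union bound over a grid excludes eigenvalues in $[\mathfrak b_N+N^{-2/3+\varepsilon},\mathfrak b_N+c]$. The rest of the interval is covered by Theorem A(i), applied to $H$. In (W), the same argument excludes all eigenvalues above $\mathfrak b_N+N^{-2/3+\varepsilon}$. ∎

### 5.4. Conclusion

Fix $\varepsilon>0$ much smaller than $\delta$, and set
$$\eta=N^{-2/3-\varepsilon},\qquad \ell=N^{-2/3-\varepsilon/2},\qquad\kappa_0=N^{-2/3+\varepsilon/10}.$$
For $E=\mathfrak b_N+O(N^{-2/3})$, let $\mathcal N(E)$ be the number of extremal eigenvalues at $\mathfrak b$ that are at least $E$. We approximate it, as in [EYY], by
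$$\widetilde{\mathcal N}(E)=\frac\eta\pi\int_E^{\mathfrak b_N+2\kappa_0}\operatorname{tr}\Gamma(x+i\eta)^2\,dx .$$

*Step 1: Smoothing.* For both $H$ and $H'$, w.o.p.,
$$\widetilde{\mathcal N}(E+\ell)-o(1)\le\mathcal N(E)\le\widetilde{\mathcal N}(E-\ell)+o(1). \tag{5.6}$$
Indeed, no extremal eigenvalue exceeds $\mathfrak b_N+\kappa_0$. By (4.6), the number of eigenvalues within $4\kappa_0$ of $\mathfrak b_N$ is $\prec N\kappa_0^{3/2}=N^{3\varepsilon/20}$. Each of them causes an error $O(\eta/\ell)=O(N^{-\varepsilon/2})$ in either inequality. All other eigenvalues contribute at most
$$C\eta\kappa_0\operatorname{tr}\Gamma(\mathfrak b_N+i\kappa_0)^2\prec N\eta\sqrt{\kappa_0}=N^{-19\varepsilon/20}.$$

*Step 2: Comparison.* Let $F$ be a smooth function, bounded together with its derivatives, of finitely many variables $\widetilde{\mathcal N}(E_l)$. These may belong to different regular edges. We claim that
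$$\mathbb EF(H)-\mathbb EF(H')\to0. \tag{5.7}$$

For each $x$ in the range of integration, $\Gamma(x+i\eta)\le N^{2\varepsilon}\Gamma(\mathfrak b_N+iN^{-2/3})$. By Proposition 5.4 and the dyadic bound in its proof, (5.4) holds at $x+i\eta$ with $\Lambda=N^{3\varepsilon}$.

Take $T$ proportional to the identity. Then each $\widetilde{\mathcal N}(E_l)$ is an average over $x$ of deterministic multiples of $Q$, and these multiples are $\prec N^{C\varepsilon}$. By continuity, the bounds on $Q$ and $q$ hold simultaneously in $x$, outside an event satisfying (5.5).

Insert the expansion of Lemma 5.1(a) into $F$. Outside that event, the Taylor remainder after degree three is at most $N^{C\varepsilon}q_0^2$ times an average over $x$ of $d(H_\theta^\alpha,Z)^2$. On that event it is at most $N^C|Z|^4$. By (5.3) and Lemma 5.2 with $p=0$,
$$\Big|\frac d{d\theta}\mathbb EF(H_\theta)\Big|\le N^{C\varepsilon}R^2/\eta+N^{-D}\le N^{C\varepsilon-2\delta}.$$
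This proves (5.7).

*Step 3: End of the proof.* The event $\{\lambda_l^{\mathfrak b}<E\}$ equals $\{\mathcal N(E)\le l-1\}$. Take for $F$ a product of smooth monotone cutoffs. By (5.6) and (5.7), the joint distribution function of the extremal eigenvalues of $H$ lies, up to $o(1)$, between two values of the corresponding function for $H'$. The arguments of these two values are shifted by $2\ell=o(N^{-2/3})$.

By Proposition 4.4, the function for $H'$ converges to the required limit, which is continuous. This proves Theorem 2(b) and (c).

In setting (W), we obtain the Tracy–Widom limit for $\gamma N^{2/3}(\lambda_{\max}(H)-\mathfrak b_N)$. Theorem 3 follows, because $\lambda_{\max}(XX^*)=\lambda_{\max}(H)^2$.

Finally, if all third moments vanish, then $Y$ is Gaussian and $\varepsilon_N=N^{-1}$. In that case $\mathfrak b_N$ may be replaced by $\mathfrak b$. ∎
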